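\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Shv}{\on{Shv}}
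\newcommand{\ShvN}{\on{Shv}_{\mathcal N}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\Av}{\on{Av}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Div}{\on{Div}}
\newcommand{\Fl}{\on{Fl}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\ssupp}{\on{SS}}
\newcommand{\is}{\simeq}

\begin{document}
\title{Real curves, Hecke eigensheaves and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective real curve of genus at least two with real points, and let $\Sigma$ be the quotient of $C(\bC)$ by complex conjugation. For every $n$ we construct Hecke eigensheaves on the moduli stack of real vector bundles of rank $n$ on $C$, with any eigenvalue in a Zariski dense open subset of the stack of rank $n$ local systems on $\Sigma$. The eigensheaves are constructible, have nilpotent singular support, and vanish on all sufficiently unstable bundles. They are also eigensheaves for the image of the complex Satake category in the real Satake category, acting at any real point. This proves, for generic parameters, the existence part of the geometric Langlands correspondence for $\GL_n(\bR)$ in every genus at least two.
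\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over $\bR$ of genus $g\geq2$, and assume $C(\bR)\neq\emptyset$. The quotient $\Sigma$ of $C(\bC)$ by complex conjugation $\sigma$ is a compact surface, possibly non-orientable, with boundary $C(\bR)$. The geometric Langlands program for real groups, proposed by Ben-Zvi and Nadler \cite{BZN}, relates sheaves on the moduli of real bundles on $C$ to local systems on $\Sigma$.

The theorems obtained so far in this program are local or concern genus zero. Chen and Nadler \cite{CN} identify sheaves on the moduli of real bundles on $\bP^1$ with the real Satake category of \cite{N}, and with the relative Satake category of \cite{BZSV}. Spectral descriptions for particular groups are given in \cite{CMNO,MT,CDMN}, and the twistor line is studied in \cite{C}. In higher genus, the first thing one asks of a Langlands correspondence is that local systems should be the eigenvalues of Hecke eigensheaves. For $\GL_n$ and complex curves this is the theorem of Drinfeld, Laumon, Frenkel--Gaitsgory--Vilonen and Gaitsgory \cite{D,L1,FGV,Ga}, now part of the geometric Langlands equivalence \cite{GR}. We know of no such result for $\GL_n(\bR)$ with $n\geq2$. The complex proofs use perverse sheaves or $D$-modules on the moduli of bundles, and neither tool is available on the real moduli stack.

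In this paper we construct Hecke eigensheaves for $\GL_n(\bR)$ with generic eigenvalue (Theorem \ref{main}). The proof is based on four geometric results:
(1) an extension of Laumon's sheaf across the real points of $C$ (Section \ref{s:kernels});
(2) an acyclicity theorem for modifications along a real interval (Section \ref{s:support});
(3) a microlocal estimate for local systems induced from a covering of $\Sigma$ (Section \ref{s:nilp});
(4) a computation of Euler characteristics, in which complex conjugation takes the place of Frobenius (Section \ref{s:euler}).

\subsection{Main results}
Fix $n\geq1$. Let $\Bun$ be the real analytic stack of real vector bundles of rank $n$ on $C$. Its cotangent vectors are real Higgs fields, and we write $\ShvN(\Bun)$ for the dg category of complexes of sheaves whose singular support consists of nilpotent Higgs fields. Let $\Loc$ be the stack of rank $n$ complex local systems on $\Sigma$. The group $\pi_1(\Sigma)$ is free of rank $g$, so $\Loc=\GL_n^g/\GL_n$.

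A point of the interior $\Sigma^\circ$ is a pair of conjugate points of $C(\bC)$. Modifications at such pairs define Hecke functors indexed by the representations of $\GL_n$, and hence a notion of Hecke eigensheaf (Definition \ref{d:eigen}).

\begin{thm}\label{main}
There is a Zariski dense open substack $\Loc^\circ\subset\Loc$ such that every $E\in\Loc^\circ(\bC)$ is the eigenvalue of a nonzero Hecke eigensheaf
\[\Aut_E\in\ShvN(\Bun).\]
On the bundles of each degree, $\Aut_E$ is constructible and is an extension by zero from a quasi-compact open substack.
\end{thm}

Theorem \ref{main} is proved in Section \ref{s:eigen}. It follows from our second main result, which concerns a real version of the averaging functors of \cite{FGV}. Choose a set $S\subset C(\bR)$ with one point on each connected component, and put
\begin{equation}\label{d0}
d_0=n^2|S|+n^3(2g-2).
\end{equation}
A \emph{framed} local system is a rank $n$ local system on $\Sigma$ with a trivialization along $C(\bR)\setminus S$. To a framed local system $E$ we attach a complex $\cL^d_E$ on the stack of real torsion sheaves of length $d$, and with it a Hecke functor $\Av^d_E$. For a real bundle $V'$ we also obtain a constructible complex $G^d_{E,V'}$ on $\Bun$. Its stalk at $V$ is the compactly supported cohomology of the space of injections $V\to V'$, with coefficients in the pullback of $\cL^d_E$ along the cokernel map.

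The category $\on{QCoh}(\Loc)$ acts on $\ShvN(\Bun)$ (Proposition \ref{p:action}). We write $\star$ for this action and $\kappa_E$ for the skyscraper at $E$. Put $E^\vee=E^*\otimes\on{or}_\Sigma$.

\begin{thm}\label{main2}
\begin{enumerate}
\item Let $E$ be irreducible and $d>d_0$. If $N\in\ShvN(\Bun)$ satisfies $\kappa_{E^\vee}\star N=0$, then $\Av_E^d(N)=0$.
\item Let $d>d_0$ and let $V'$ be a real bundle. Then $G^d_{E,V'}$ has nilpotent singular support for all $E$ in a Zariski dense open set of framed local systems.
\item There exist $d>d_0$ and $V'$ such that $G^d_{E,V'}\neq0$ for every framed local system $E$.
\end{enumerate}
\end{thm}

The three parts are Theorems \ref{t:support}, \ref{t:nilp} and \ref{t:nonzero} in the text. Part (2) is the main step. We prove it first for a one-parameter family of local systems induced from a covering $\widetilde\Sigma\to\Sigma$, the parameter being the monodromy of a local system on a circle. An estimate with resultants shows that each non-nilpotent microstalk is the cohomology of a \emph{locally constant} complex on that circle. It therefore vanishes for all but finitely many values of the parameter, and semicontinuity does the rest.

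\subsection{Applications}
At a real point $x$, the real Satake category of $\GL_n(\bR)$ acts on sheaves on $\Bun$ by a convolution $\star_x$. Let $\psi$ be the nearby cycles functor from the complex Satake category to the real one \cite{N,CN}. Write $\mathcal S_\rho$ for the Satake sheaf of a representation $\rho$, normalized as in Section \ref{ss:action}.

\begin{corollary}\label{c:real}
For $E\in\Loc^\circ(\bC)$, $x\in C(\bR)$ and any representation $\rho$ of $\GL_n$, we have $\psi(\mathcal S_\rho)\star_x\Aut_E\is\rho(E)_x\otimes\Aut_E$.
\end{corollary}

\begin{corollary}\label{c:faithful}
The ring of functions on the $\GL_n$-character variety of $\Sigma$ acts faithfully on $\ShvN(\Bun)$.
\end{corollary}

\begin{remark}
The averaging functors, and the use of Euler characteristics to study them, come from \cite{FGV,Ga}. The study of their kernels by singular support goes back to Laumon \cite{L1}. The spectral action is a real version of the theorem of Nadler and Yun \cite{NY}. Lemma \ref{l:trunc} is a real version of a result in \cite[\S14.1]{AGKRRV}, for the open substacks of \cite{DG}. Section \ref{s:nilp} is guided by the expectation that an eigensheaf is a quantization of a Hitchin fibre; see \cite{KW}, and \cite{BS} for real curves. The complex theorem of \cite{FGV,Ga} is used in Section \ref{s:euler}, and only there.
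\end{remark}

\subsection{Further questions}
We do not prove that $\Loc^\circ$ contains every irreducible local system, we do not classify the eigensheaves with a given eigenvalue, and we do not treat other groups or curves without real points. Genericity is used only in Theorem \ref{main2}(2). Thus the following statement would give eigensheaves for all irreducible local systems, by the same proof.

\begin{conjecture}
Theorem \ref{main2}(2) holds for every irreducible $E$ when $d$ is larger than a bound depending only on $n$ and $C$.
\end{conjecture}

\subsection{Organization}
In Section \ref{s:hecke}, we study Hecke functors and their effect on singular support.
In Section \ref{s:kernels}, we construct the kernels $\cL_E^d$.
In Sections \ref{s:support}, \ref{s:nilp} and \ref{s:euler}, we prove the three parts of Theorem \ref{main2}.
In Section \ref{s:eigen}, we prove Theorem \ref{main} and its corollaries.

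\section{Real bundles and Hecke functors}\label{s:hecke}
In this section we bound the singular support of Hecke functors, and we deduce the spectral action.

\subsection{Sheaves on real stacks}\label{ss:sheaves}
Our algebraic stacks are locally of the form $Y/\GL_N$, with $Y$ a variety over $\bR$. By Hilbert's Theorem 90, their real points form the semi-analytic stacks $Y(\bR)/\GL_N(\bR)$ of \cite[Appendix A]{CN}. We call $Y(\bR)$ a chart. Outside Section \ref{s:euler}, all stacks are stacks of real points, and all coherent sheaves and Higgs fields are defined over $\bR$. We write $\Omega$ for the canonical bundle of a curve.

We write $\Shv(-)$ for the dg category of all complexes of sheaves of $\bC$-vector spaces. An object is \emph{constructible} if on each chart it is bounded, has finite-dimensional stalks, and is constructible for a semialgebraic stratification. On products with a circle we allow subanalytic stratifications. We use the following facts about singular support from \cite{KS}.

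\begin{enumerate}
\item[(S1)] We have the usual estimates for external products, pullback along submersions, and proper pushforward \cite[\S5.4]{KS}. A complex on $Y\times Z$ whose singular support has zero $Z$-component is, locally on $Z$, pulled back from $Y$.
\item[(S2)] If $\pm df\notin\ssupp(F)$ along $\{f=\epsilon\}$, then $\ssupp(F_{\{f>\epsilon\}})\subset\ssupp(F)+\bR\,df$ \cite[\S5.4]{KS}. Every covector in $\ssupp(\varinjlim F_i)$ is a limit of covectors in $\bigcup_i\ssupp(F_i)$ \cite[Exercise V.7]{KS}.
\item[(S3)] Let $Z$ be a compact manifold, $y\in Y$, and $F\in\Shv(Y\times Z)$ constructible. Microlocalization along $\{y\}\times Z$ commutes with pushforward along $Z$ \cite[\S4.3]{KS}. Let $\phi\in T^*_yY$. If $\ssupp(F)$ has zero $Z$-component near each covector $(y,z;\phi,0)$, then $\mu_{\{y\}\times Z}F$ is locally constant along $\{\phi\}\times Z$ \cite[Theorem 6.4.1]{KS}.
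\end{enumerate}

\subsection{Cotangent spaces}
The stack of coherent sheaves on $C$ is smooth. Its cotangent space at $M$ is the space $\Hom(M,M\otimes\Omega)$ of Higgs fields. The stack of filtered sheaves $0=M_0\subset\dots\subset M_k=M$ is also smooth. The following lemma is standard.

\begin{lemma}\label{l:cot}
Let $\phi$ be a Higgs field on $M$, and let $\phi_i$ be Higgs fields on the $M_i/M_{i-1}$. Then $\phi$ and $(\phi_i)$ have the same pullback to the stack of filtered sheaves if and only if $\phi$ preserves the filtration and induces the $\phi_i$.
\end{lemma}
\begin{proof}
Let $\cE$ be the complex $R\cH om(M,M)$. Let $\cE_0$ and $\cE_{-1}$ be the complexes of endomorphisms which preserve, respectively lower, the filtration. The trace pairing identifies the dual of $\cE_0$ with $\cE/\cE_{-1}$. So the cotangent space of the stack of filtered sheaves is $H^0((\cE/\cE_{-1})\otimes\Omega)$, and the two pullbacks are induced by
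$\cE\to\cE/\cE_{-1}\leftarrow\cE_0/\cE_{-1}$.
The fibre product of these maps is $\cE_0$. The lemma follows.
\end{proof}

\subsection{Hecke functors}
Let $\cT=\bigsqcup_d\cT^d$ be the stack of real torsion sheaves, graded by length. Let $\cH^d$ be the stack of inclusions $V\subset V'$ of rank $n$ bundles with quotient of length $d$, and put
\[p(V\subset V')=V,\qquad q(V\subset V')=V',\qquad \tau(V\subset V')=V'/V.\]
The maps $p,q$ are proper. The maps $(p,\tau)$ and $(q,\tau)$ are smooth, with fibres open in $\Ext^1(T,V)$ and $\Hom(V',T)$ respectively. For a manifold $Z$ and a kernel $\cL\in\Shv(\cT^d\times Z)$, define functors $\Shv(\Bun)\to\Shv(\Bun\times Z)$ by
\[\Av_\cL(F)=q_!(p^*F\otimes\tau^*\cL),\qquad \Av^t_\cL(F)=p_!(q^*F\otimes\tau^*\cL).\]

\begin{lemma}\label{l:ss}
\begin{enumerate}
\item Let $(V',\phi';z,\zeta)\in\ssupp(\Av_\cL F)$. Then $\phi'$ preserves some $V\subset V'$ of colength $d$, and the induced Higgs fields $\phi$ on $V$ and $\xi$ on $T=V'/V$ satisfy $(V,\phi)\in\ssupp(F)$ and $(T,\xi;z,\zeta)\in\ssupp(\cL)$.
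\item Let $(V,\phi;z,\zeta)\in\ssupp(\Av^t_\cL F)$. Then $\phi$ extends to some $V'\supset V$ of colength $d$, and the induced Higgs field $\xi$ on $T=V'/V$ satisfies $(T,-\xi;z,\zeta)\in\ssupp(\cL)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Combine (S1) with Lemma \ref{l:cot}.
\end{proof}

For $z\in\Sigma$, let $k(z)$ be the residue field of the corresponding closed point of $C$.

\begin{corollary}\label{c:lisse}
Let $N\in\ShvN(\Bun)$.
\begin{enumerate}
\item For any $\cL\in\Shv(\cT^d)$, we have $\Av_\cL(N)\in\ShvN(\Bun)$.
\item Let $Z$ be $\Sigma^\circ$ or $\partial\Sigma$, and let $k\geq1$. Let $\cL$ be a local system on the closed substack $\{(T,z)\mid T\is k(z)^{\oplus k}\}$ of $\cT\times Z$. Then, locally on $Z$, the complex $\Av_\cL(N)$ is pulled back from an object of $\ShvN(\Bun)$.
\end{enumerate}
\end{corollary}
\begin{proof}
In Lemma \ref{l:ss}(1), if $\phi$ is nilpotent then so are $\phi'$ and $\xi$. This gives (1). In (2), $\ssupp(\cL)$ is a conormal bundle, on which $\zeta$ is determined linearly by the trace of $\xi$. So $\zeta=0$, and (S1) applies.
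\end{proof}

\subsection{The spectral action}\label{ss:action}
Let $H:\Shv(\Bun)\to\Shv(\Bun\times\Sigma^\circ)$ be the functor of Corollary \ref{c:lisse}(2) for $k=1$ and the constant sheaf. Its kernel is the constant sheaf in degree zero on a family of projective spaces $\bP^{n-1}(\bC)$.

Locally on $\Sigma^\circ$, a real modification is the same as a modification at one of the two conjugate points. So the geometric Satake equivalence gives, locally on $\Sigma^\circ$, a factorizable action of $\on{Rep}(\GL_n)$. We normalize it so that the standard representation acts by $H$. The symmetric groups act on the powers of $H$ by the Springer action, which is the unique extension of the permutation action at distinct points. Neither $H$ nor this action depends on which of the two conjugate points is chosen. These data determine the action of $\on{Rep}(\GL_n)$, so the local actions glue. We obtain functors
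\[H_{\rho_1,\dots,\rho_k}:\Shv(\Bun)\to\Shv(\Bun\times(\Sigma^\circ)^k),\]
compatible with composition, permutations and restriction to diagonals.

\begin{definition}\label{d:eigen}
A \emph{Hecke eigensheaf} with eigenvalue $E$ is a complex $F$ on $\Bun$ together with isomorphisms
$H_{\rho_1,\dots,\rho_k}(F)\is F\boxtimes\rho_1(E)\boxtimes\dots\boxtimes\rho_k(E)$
that are compatible with these structures.
\end{definition}

\begin{prop}\label{p:action}
There is an action $\star$ of $\on{QCoh}(\Loc)$ on $\ShvN(\Bun)$ under which the universal local system $\cE$ acts by $H$. Perfect complexes preserve constructibility, and preserve the property of being an extension by zero from a quasi-compact open substack.
\end{prop}
\begin{proof}
By Corollary \ref{c:lisse}(2) and induction on $k$, the functors $H_{\rho_1,\dots,\rho_k}$ take $\ShvN(\Bun)$ to local systems on $(\Sigma^\circ)^k$ with values in $\ShvN(\Bun)$. For any cocomplete dg category, a compatible system of such locally constant functors is the same as an action of $\on{QCoh}(\Loc)$; see \cite{NY} and \cite[\S8]{AGKRRV}.

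A perfect complex on $\GL_n^g/\GL_n$ is a retract of a finite complex of bundles attached to representations. These bundles act by Hecke functors at a point, which preserve the two properties.
\end{proof}

Let $\kappa_E$ be the pushforward of $\bC$ along the point $E:\on{pt}\to\Loc$. For $N\in\ShvN(\Bun)$, the object $\kappa_E\star N$ is a Hecke eigensheaf with eigenvalue $E$. If $E$ is irreducible, it is a closed point of $\Loc$ with automorphism group $\mathbb G_m$, and
\begin{equation}\label{kappa}
\kappa_E=\bigoplus_{w\in\bZ}\kappa_E(w),
\end{equation}
where $\kappa_E(w)$ is the simple coherent sheaf at $E$ of central weight $w$. Each $\kappa_E(w)$ is perfect, since $\Loc$ is smooth. Its action changes the degree of bundles by $2w$.

\section{Real Laumon kernels}\label{s:kernels}
In this section we extend Laumon's sheaf across the boundary of $\Sigma$, and we bound its singular support for induced local systems.

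\subsection{Factorizable sheaves}
For $O\subset\Sigma$, let $\cT(O)\subset\cT$ be the locus of sheaves supported over $O$. For disjoint open sets we have $\cT(O_1\sqcup O_2)=\cT(O_1)\times\cT(O_2)$. A \emph{factorizable sheaf} on an open set $O$ is a complex on $\cT(O)$ with a coherent system of isomorphisms between its restrictions to these products and the external products of its restrictions to the factors.

Factorizable sheaves on $O'$ and $O''$ that are identified over $O'\cap O''$ glue to one on $O'\cup O''$. Indeed, consider the open substacks $\cT(O_1\sqcup O_2)$ with $O_1\subset O'$ and $O_2\subset O''$ disjoint. They cover $\cT(O'\cup O'')$ and are closed under finite intersections. The external products on them form a descent datum.

We will glue the following two examples.

(a) Let $\Fl$ be the stack of filtered torsion sheaves $0=T_0\subset T_1\subset\dots\subset T_n=T$, with steps of arbitrary length. It is smooth, and the map $\Fl\to\cT$ is proper. Let $\cB$ be the pushforward of the constant sheaf. It is factorizable on $\Sigma$.

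(b) Locally, $\cT^{2a}(\Sigma^\circ)$ is the stack of torsion sheaves of length $a$ on a complex curve. So a local system $E$ on $\Sigma^\circ$ defines Laumon's sheaf $\cL^\circ_E$ \cite{L1}. It is the sheaf of $S_a$-invariants in the pushforward of $E^{\boxtimes a}$ from the stack of complete flags. Up to shift it is perverse, and it is the intermediate extension of the local system with fibre $E_{z_1}\otimes\dots\otimes E_{z_a}$ at $k(z_1)\oplus\dots\oplus k(z_a)$, for distinct $z_i$. It is factorizable on $\Sigma^\circ$.

The map $\Fl\to\cT$ is small over $\cT(\Sigma^\circ)$. Hence $\cB|_{\cT(\Sigma^\circ)}\is\cL^\circ_{\bC^n}$, canonically. Since these are intermediate extensions, the isomorphism is compatible with factorization, with no higher coherence to check.

\subsection{The kernels}
The set $\partial^\circ=\partial\Sigma\setminus S$ is a union of $|S|$ open intervals $I$. Choose a neighbourhood $O$ of $\partial^\circ$ in $\Sigma\setminus S$ whose components have the form $I\times[0,1)$. A framing of $E$ is the same as a trivialization over $O$. Framed local systems are parametrized by the irreducible variety $\cR=\GL_n^{g+|S|-1}$, and the map $\cR\to\Loc$ is smooth and surjective.

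\begin{definition}
Let $E\in\cR(\bC)$. Using the framing, glue $\cB$ on $O$ to $\cL^\circ_E$ on $\Sigma^\circ$. Let $\cL_E$ be the extension by zero of the result from $\cT(\Sigma\setminus S)$ to $\cT$. We write $\cL_E^d$ for its restriction to $\cT^d$, and $\Av_E^d$ for the associated functor.
\end{definition}

Locally on $\cT(\Sigma\setminus S)$, the complex $\cL_E$ is isomorphic to $\cB$. So it is constructible, and its stalk at $T$ has Euler characteristic
\begin{equation}\label{chiL}
\chi(\cL_{E,T})=
\begin{cases}
b(T)&\text{if the support of $T$ misses $S$},\\
0&\text{otherwise},
\end{cases}
\end{equation}
where $b(T)$ is the Euler characteristic of the space of real $n$-step filtrations of $T$. In particular it does not depend on $E$.

The construction also applies to the universal framed local system, with coefficients in $R=\cO(\cR)$. It gives a complex of sheaves of $R$-modules which, over $\cT(\Sigma\setminus S)$, is locally isomorphic to $\cB\otimes R$. Its fibre at each point $E$ of $\cR$ is $\cL_E$.

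For a real bundle $V'$, let $Q=q^{-1}(V')\subset\cH^d$. This is the compact manifold of real subsheaves of colength $d$ in $V'$. Define
\[G^d_{E,V'}=(p|_Q)_!(\tau^*\cL_E^d|_Q).\]
By base change, $G^d_{E,V'}=\Av^t_{\cL_E^d}(\delta)$, where $\delta$ is the $!$-pushforward of $\bC$ along the point $V':\on{pt}\to\Bun$. The stalk of $\Av_E^d(F)$ at $V'$ is $R\Gamma(Q,p^*F\otimes\tau^*\cL_E^d)$. So Verdier duality on $Q$ gives
\begin{equation}\label{duality}
(\Av_E^d(F)_{V'})^*\is R\Hom(F,\bD G^d_{E,V'})
\end{equation}
for every $F\in\Shv(\Bun)$.

\subsection{Induced local systems}\label{ss:induced}
Choose a connected covering $\pi:\widetilde\Sigma\to\Sigma$ of degree $n$. It comes from an \'etale map $\widetilde C\to C$ of geometrically connected real curves, under which every real point splits completely. Number the sheets over each component of $O$.

For $\beta\in H^0(\widetilde C,\Omega)$, consider the norm
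\[P_\beta(y)=\on{Nm}_{\widetilde C/C}(y-\beta)=y^n+p_1y^{n-1}+\dots+p_n,\qquad p_i\in H^0(C,\Omega^i).\]
This polynomial is irreducible over $\bR(C)$ unless $\beta$ is pulled back from an intermediate covering other than $\widetilde C$. There are finitely many such coverings, and they have smaller genus because $g\geq2$. The forms with integral periods on the real Jacobian of $\widetilde C$ make up a lattice in $H^0(\widetilde C,\Omega)$. So we can fix a form $\beta$ in this lattice such that $P_\beta$ is irreducible.

Let $\Div$ and $\widetilde\Div$ be the spaces of real effective divisors on $C$ and on $\widetilde C$, and let $\bT=\bR/\bZ$. Through the Abel--Jacobi map, $\beta$ defines a real analytic map $u:\widetilde\Div\to\bT$. Its differential $du$ is the sum of the values of $\beta$ at the complex points of the divisor.

For $z\in\bC^\times$, let $\bC_z$ be the rank one local system on $\bT$ with monodromy $z$. The local system $u^*\bC_z$ can be described by a connection whose form is a constant multiple of $du$. This description makes it factorizable, and primitives of $\beta$ trivialize it factorizably over $\pi^{-1}(O)$. Let $L_z$ be its restriction to the interior of $\widetilde\Sigma$, viewed as a space of divisors of degree two. Then $E_z=\pi_*L_z$ is a framed local system of rank $n$.

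We now realize all the kernels $\cL_{E_z}$ at once. Put $\widetilde\cT=\cT\times_{\Div}\widetilde\Div$. Let $O'\subset\Sigma$ be an evenly covered open set with numbered sheets. Over $O'$ there is a proper map $\Fl\to\widetilde\cT$, which places the divisor of $T_i/T_{i-1}$ on the $i$-th sheet. Consider the pushforward of the constant sheaf. Over $\Sigma^\circ$ the map is small and birational, so the pushforward is a shifted intersection complex and does not depend on the numbering. Over $O$ we have fixed a numbering. Hence these pushforwards glue to a complex on $\widetilde\cT(\Sigma\setminus S)$.

Extend this complex by zero, and push it forward along the proper map $(T,D)\mapsto(T,u(D))$. We obtain a constructible complex $\widehat\cL$ on $\cT^d\times\bT$, and
\begin{equation}\label{mellin}
\cL^d_{E_z}\is\on{pr}_*(\widehat\cL\otimes\bC_z),
\end{equation}
where $\on{pr}$ is the projection to $\cT^d$. Indeed, over $O$ both sides are $\cB$. Over $\Sigma^\circ$ they are intermediate extensions of the same local system, and the identifications on the overlap agree.

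We write covectors on $\bT$ as real numbers $c$. Let $1_S$ be the canonical section of $\cO_C(S)$.

\begin{prop}\label{p:sskernel}
If $(T,\xi;\theta,c)\in\ssupp(\widehat\cL)$, then $1_S^n\cdot P_{-c\beta}(\xi)=0$ on $T$.
\end{prop}
\begin{proof}
First suppose that the support of $T$ misses $S$. Near $T$, the complex $\widehat\cL$ is the pushforward of the constant sheaf along a proper map $\Fl\to\cT\times\bT$. Let $\beta_1,\dots,\beta_n$ be the local branches of $\beta$. On $\Fl$, the form $du$ is the pullback of the scalar Higgs fields $\beta_i$ on the $T_i/T_{i-1}$. By (S1) and Lemma \ref{l:cot}, $\xi$ preserves a filtration of $T$ and acts on its graded pieces by the $-c\beta_i$. Hence
\begin{equation}\label{interior}
P_{-c\beta}(\xi)=\prod_{i=1}^n(\xi+c\beta_i)=0.
\end{equation}

Now suppose that the support of $T$ meets $S$. Choose real local coordinates $t$ centred at the points of $S$, and trivialize $\Omega$ there by $dt$. A sheaf $T_1$ near $T$ decomposes as $T_1'\oplus T_1''$, where $T_1'$ is the part that specializes to the part $T'$ of $T$ supported on $S$. Put $f(T_1)=|\det(t\,|\,T_1')|$. Near $T$ we have
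\[\widehat\cL=\varinjlim_{\epsilon\to0}\widehat\cL_{\{f>\epsilon\}}.\]
On $\{f>0\}$, the covector $d\log f$ is the Higgs field equal to $t^{-1}$ on $T_1'$ and to zero on $T_1''$. It is not nilpotent. By \eqref{interior} with $c=0$, the level sets $\{f=\epsilon\}$ are therefore non-characteristic.

By (S2), the covector $(T,\xi,c)$ is a limit of covectors $(T_m,\xi_m,c_m)$ such that, for some real numbers $s_m$,
\[\prod_i(t\xi_m-s_m+c_mt\beta_i)=0\ \text{ on }T_m',\qquad P_{-c_m\beta}(\xi_m)=0\ \text{ on }T_m''.\]
On $T_m'$, the eigenvalues of $t$ tend to zero. Those of the commuting operators $\xi_m$ and $c_m\beta_i$ remain bounded. So the first equation forces $s_m\to0$. In the limit we get $t^nP_{-c\beta}(\xi)=0$ on $T'$ and $P_{-c\beta}(\xi)=0$ on $T''$. The proposition follows.
\end{proof}

\section{Spectral support of the averaging functor}\label{s:support}
In this section we prove Theorem \ref{main2}(1). We treat modifications at real points and at non-real points separately.

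\subsection{Modifications along an interval}
Let $I$ be a component of $\partial^\circ$, with a chosen orientation. Let $B_I^j$ be the Hecke functor whose kernel is the constant sheaf on $\cT^j(I)$, extended by zero.

\begin{prop}\label{p:interval}
If $j>n$, then $B_I^j(N)=0$ for all $N\in\ShvN(\Bun)$.
\end{prop}
\begin{proof}
We use a conical resolution in the style of Vassiliev \cite{V}. For $T\in\cT^j(I)$, let $x(T)$ be the smallest point of its support. This is a continuous function of $T$. Let $T[x]\subset H^0(T)$ be the subspace annihilated by the maximal ideal of $x$.

Let $Y\to\cT^j(I)$ be the space of nonzero positive semidefinite tensors in $\Sym^2T[x(T)]$, taken up to positive scalars. It is closed in the sphere bundle of $\Sym^2H^0(T)$. Its fibres are homeomorphic to nonempty compact convex sets. So the constant sheaf on $\cT^j(I)$ is the pushforward of the constant sheaf on $Y$.

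Stratify $Y$ by the rank $k\geq1$ of the tensor. The stratum of rank $k$ is a bundle of open cells over
\[Z_k=\{T_1\subset T\mid T_1\is k(x)^{\oplus k}\text{ for some $x\in I$, and $x\leq x'$ for all $x'\in\on{supp}(T/T_1)$}\}.\]
The cell consists of the positive definite tensors on $T_1$ up to scalars. Integration along the cells gives a shifted local system $o_k$ of rank one, which depends only on $T_1$. It suffices to show that the kernel obtained by $!$-pushforward of $o_k$ from $Z_k$ kills $N$.

A quotient of a bundle of rank $n$ is locally generated by $n$ elements. So we may assume $k\leq n$, and then $T/T_1\neq0$. Let $N_k\in\Shv(\Bun\times I)$ be the result of applying the kernel $o_k$ to $N$, as in Corollary \ref{c:lisse}(2). It is locally constant along $I$.

The stalk at $V'$ that we want is computed by integrating over subsheaves $V_1\subset V'$ with $V'/V_1\in\cT^{j-k}(I)$. The integrand at $V_1$ is
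\[R\Gamma_c\big(\{x\in I\mid x\leq x(V'/V_1)\},\ N_k|_{\{V_1\}\times I}\big).\]
This is the compactly supported cohomology of a locally constant complex on a half-open interval. So it is zero.
\end{proof}

\subsection{Modifications in the interior}
Let $\Av^{\circ,a}_E$ be the Hecke functor whose kernel is $\cL_E^\circ$ on $\cT^{2a}(\Sigma^\circ)$, extended by zero. By the definition of Laumon's sheaf, it is the functor of $S_a$-invariants in the $a$-th power of $F\mapsto R\Gamma_c(\Sigma^\circ,E\otimes H(F))$. So on $\ShvN(\Bun)$ it is the action of the perfect complex
\[\mathcal K^a=\Sym^aR\Gamma_c(\Sigma^\circ,E\otimes\cE).\]

\begin{lemma}\label{l:K}
If $E$ is irreducible and $a>(g-1)n^2$, then $\mathcal K^a$ is supported at the point $E^\vee$.
\end{lemma}
\begin{proof}
Let $E'\in\Loc(\bC)$. The complex $R\Gamma_c(\Sigma^\circ,E\otimes E')$ lives in degrees $1$ and $2$, and has Euler characteristic $(1-g)n^2$. Its $H^2$ is dual to $\Hom(E',E^\vee)$, which vanishes unless $E'\is E^\vee$. So away from $E^\vee$, the complex $R\Gamma_c(\Sigma^\circ,E\otimes\cE)$ is a vector bundle of rank $(g-1)n^2$ placed in degree $1$. Its symmetric powers are shifted exterior powers of this bundle.
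\end{proof}

\begin{thm}\label{t:support}
Let $E\in\cR(\bC)$ be irreducible and let $d>d_0$. If $N\in\ShvN(\Bun)$ and $\kappa_{E^\vee}\star N=0$, then $\Av_E^d(N)=0$.
\end{thm}
\begin{proof}
Stratify $\cT^d(\Sigma\setminus S)$ by the locally closed substacks $\cT^{2a}(\Sigma^\circ)\times\cT^j(\partial^\circ)$, with $2a+j=d$. By factorization, $\cL_E$ restricts to $\cL_E^\circ\boxtimes\cB$ on each of them. The functor with kernel $\cB|_{\cT^j(\partial^\circ)}$ is a direct sum of compositions of $n|S|$ functors $B_I^{j_i}$, with $n$ factors for each interval and $\sum j_i=j$. Thus $\Av_E^d(N)$ is a finite extension of objects
\[B_{I_1}^{j_1}\circ\dots\circ B_{I_{n|S|}}^{j_{n|S|}}(\mathcal K^a\star N),\qquad 2a+\sum j_i=d.\]
By \eqref{d0}, either $a>(g-1)n^2$ or some $j_i$ exceeds $n$.

In the first case, Lemma \ref{l:K} shows that $\mathcal K^a$ is a finite extension of shifts of the sheaves $\kappa_{E^\vee}(w)$. These kill $N$, by \eqref{kappa}. In the second case, all the intermediate objects lie in $\ShvN(\Bun)$ by Corollary \ref{c:lisse}(1), and Proposition \ref{p:interval} applies.
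\end{proof}

\section{Nilpotence}\label{s:nilp}
In this section we prove Theorem \ref{main2}(2). We first reduce to a quasi-compact open substack, and then treat the local systems $E_z$.

\subsection{Truncation}
Consider the bundles of a fixed degree $e$. For such a bundle $V$, let $h_V:[0,n]\to\bR$ be its concave Harder--Narasimhan polygon. For an integer $m\geq g$, put
\[\theta_m(k)=ke/n+mk(n-k),\qquad U_m=\{V\mid h_V(k)\leq\theta_m(k)\text{ for }k=1,\dots,n-1\}.\]
The $U_m$ are quasi-compact open substacks, and they exhaust the bundles of degree $e$. Let $j:U_m\to\Bun$ be the inclusion.

\begin{lemma}\label{l:trunc}
If a constructible complex $F_0$ on $U_m$ has nilpotent singular support, then so does $F=j_!F_0$.
\end{lemma}
\begin{proof}
For $V\notin U_m$, let $\epsilon(V)>0$ be the maximum of $h_V(k)-\theta_m(k)$ over integers $k$. Let $k(V)$ be the largest integer at which it is attained. We show that every $(V,\phi)\in\ssupp(F)$ is nilpotent, by induction on the pair $(\epsilon(V),k(V))$ in lexicographic order.

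The second difference of $\theta_m$ is $-2m$. So $h_V$ has a vertex at $k=k(V)$, where its slope drops by at least $2m>2g-2$. Let $V_1\subset V$ be the corresponding step of the Harder--Narasimhan filtration, and put $V_2=V/V_1$. Then
\[\Hom(V_1,V_2)=0,\qquad\Hom(V_1,V_2\otimes\Omega)=0,\qquad\Ext^1(V_2,V_1)=0.\]
Hence $V\is V_1\oplus V_2$, and $\phi$ preserves $V_1$. Let $\phi_1,\phi_2$ be its diagonal blocks. It suffices to show that they are nilpotent.

Let $\mathcal M$ be an open neighbourhood of $(V_1,V_2)$, in the stack of pairs of bundles, on which the three vanishing statements hold. Let $\cY\to\mathcal M$ be the vector bundle of extensions $0\to V_2'\to V_v\to V_1'\to0$. The map $\cY\to\Bun$ is smooth, since $\Ext^1(V_2',V_1')=0$. The pullback $F_\cY$ of $F$ is conic, because scaling is induced by automorphisms of $V_1'$. It vanishes on the zero section, which maps to the complement of $U_m$.

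Work over a chart of $\mathcal M$, and choose a unit sphere bundle $\mathbb S\subset\cY$. Then $F_\cY$ is the pushforward of $F_\cY|_{\mathbb S}\boxtimes\bC_{(0,\infty)}$ along the proper map $\mathbb S\times\bR\to\cY$, $(v,r)\mapsto rv$. By (S1), there is a nonzero $v\in\Ext^1(V_1,V_2)$ at which the pullback of $(\phi_1,\phi_2)$ lies in $\ssupp(F_\cY)$. By Lemma \ref{l:cot}, there is then a covector $(V_v,\phi_v)\in\ssupp(F)$ that preserves $V_2$ and induces $\phi_1$ and $\phi_2$.

We have $h_{V_v}\leq h_V$, and the inequality is strict at $k$. Indeed, otherwise $V_v$ would have a subbundle with the rank and degree of $V_1$. By the gap in slopes it would map isomorphically to $V_1$, and so split the extension. Thus either $V_v\in U_m$, or $V_v$ precedes $V$ in the induction. In both cases $\phi_v$ is nilpotent, and hence so are $\phi_1$ and $\phi_2$.
\end{proof}

\subsection{The microlocal estimate}
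Keep the notation of Section \ref{ss:induced}. For a Higgs field $\phi$ on a bundle, put $\chi_\phi(y)=\det(y-\phi)$.

\begin{prop}\label{p:resultant}
Let $d>d_0$ and let $F\in\Shv(\Bun)$. If $(V,\phi;\theta,c)\in\ssupp(\Av^t_{\widehat\cL}F)$ and $c\neq0$, then $\chi_\phi=P_{c\beta}$.
\end{prop}
\begin{proof}
By Lemma \ref{l:ss}(2) and Proposition \ref{p:sskernel}, the field $\phi$ extends to a bundle $V'\supset V$ such that $T=V'/V$ has length $d$ and the induced field $\xi$ satisfies $1_S^nP_{c\beta}(\xi)=0$. By the Cayley--Hamilton theorem, we also have $\chi_\phi(\xi)=0$. Hence $T$ is annihilated by the section
\[1_S^n\cdot\on{Res}(\chi_\phi,P_{c\beta})\in H^0(C,\Omega^{n^2}(nS)).\]
Suppose this section is nonzero. As $T$ is a quotient of a bundle of rank $n$, we get
\[d\leq n\big(n^2(2g-2)+n|S|\big)=d_0,\]
a contradiction. So the resultant vanishes, and the two polynomials have a common factor. Both are monic of degree $n$, and $P_{c\beta}$ is irreducible for $c\neq0$. Therefore they are equal.
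\end{proof}

\begin{thm}\label{t:nilp}
Let $d>d_0$ and let $V'$ be a real bundle. There is a nonempty Zariski open subset of $\cR$ on which $G^d_{E,V'}$ has nilpotent singular support.
\end{thm}
\begin{proof}
Write $G_E=G^d_{E,V'}$. Since $Q$ is compact, its image in $\Bun$ lies in some $U_m$. So $G_E=j_!j^*G_E$ for all $E$. By Lemma \ref{l:trunc}, it suffices to study $G_E$ on a chart $Y$ covering $U_m$.

The universal kernel gives a complex $G_R$ of sheaves of $R$-modules on $Y$, whose fibres over $\cR$ are the $G_E$. It has perfect stalks, and it is constructible for a finite semialgebraic $\mu$-stratification. Let $\Lambda$ be the union of the conormal bundles of the strata. Let $\Lambda^\circ\subset\Lambda$ be the open dense subset where $\Lambda$ locally coincides with one of these bundles. It has finitely many connected components.

The singular support of each $G_E$ is the closure of a union of such components. A component occurs if and only if $(\mu_{\{y\}}G_E)_\phi\neq0$ at one, equivalently any, of its points $(y,\phi)$; see \cite[\S\S6.5, 6.6, 8.4]{KS}. Only components consisting of Higgs fields can occur. In each of these that is not contained in the nilpotent cone, choose a non-nilpotent point $(y,\phi)$. We must show that the finitely many resulting complexes $(\mu_{\{y\}}G_E)_\phi$ vanish on a nonempty open subset of $\cR$.

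They are the fibres of the perfect $R$-modules $(\mu_{\{y\}}G_R)_\phi$. So their common vanishing locus is open, and it is enough to find one point in it.

Put $\cG=\Av^t_{\widehat\cL}(\delta)$, a constructible complex on $\Bun\times\bT$. By \eqref{mellin}, $G_{E_z}$ is the pushforward of $\cG\otimes\bC_z$ along $\bT$. So (S3) gives
\[(\mu_{\{y\}}G_{E_z})_\phi\is R\Gamma(\bT,\Phi\otimes\bC_z),\qquad\Phi=(\mu_{\{y\}\times\bT}\cG)|_{\{\phi\}\times\bT}.\]
As $c\to0$, the polynomial $P_{c\beta}$ tends to the polynomial with all roots zero. Since $\phi$ is not nilpotent, Proposition \ref{p:resultant} shows that every covector in $\ssupp(\cG)$ sufficiently close to $(y,\theta;\phi,0)$ has $c=0$. By (S3), the constructible complex $\Phi$ is locally constant on the circle.

Therefore $R\Gamma(\bT,\Phi\otimes\bC_z)=0$ unless $z^{-1}$ is one of the finitely many eigenvalues of the monodromy of $\Phi$. Thus $E_z$ lies in the common vanishing locus for all but finitely many $z$. The theorem follows.
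\end{proof}

\section{Euler characteristics}\label{s:euler}
In this section we prove Theorem \ref{main2}(3). By \eqref{chiL}, it reduces to a statement about constructible functions that does not involve $E$. We deduce that statement from the complex theory.

\subsection{Traces of complex conjugation}
Let $F$ be a $\sigma$-equivariant constructible complex on the complex points of a real variety or stack. The trace of $\sigma$ on the stalks of $F$ at real points is an integer-valued constructible function $\on{tr}(F)$. This construction commutes with pullbacks and tensor products. It takes $!$-pushforward along a representable map to integration along the real fibres, with respect to the compactly supported Euler characteristic. The last statement is the Lefschetz formula for an involution.

Fix an irreducible local system of rank $n$ on $\Sigma$, and let $\mathsf E$ be its pullback to $C(\bC)$. Every loop in $\Sigma$ based at a boundary point lifts to a loop in $C(\bC)$. So $\mathsf E$ is irreducible. It is $\sigma$-equivariant, and $\sigma$ acts trivially on its fibres at real points.

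Let $\mathsf L$ be Laumon's sheaf for $\mathsf E$, on the stack of complex torsion sheaves. Near a real torsion sheaf, it is equivariantly isomorphic to the pushforward of the constant sheaf from the stack of complex $n$-step filtrations. Hence
\begin{equation}\label{trL}
\on{tr}(\mathsf L)=b.
\end{equation}

\subsection{The complex theorem}
Let $\mathsf{Bun}^d$ be the stack of complex bundles of rank $n$ and degree $d+n(n-1)(g-1)$. Let $\mathsf F$ be the stack of bundles $W$ with a complete flag $(W_i)$ such that $W_i/W_{i-1}$ is isomorphic to $\Omega^{n-i}$. The $n-1$ successive extension classes in $H^1(\Omega)$ define a map $\mathsf F\to\mathbb A^{n-1}/\mathbb G_m^{n-1}$. Let $\Psi$ be the pullback to $\mathsf F$ of the $*$-extension of the constant sheaf from the open point.

Let $\varrho:\mathsf P^d\to\mathsf{Bun}^d$ classify a bundle $V'$ together with a line in $\Hom(\Omega^{n-1},V')$. The stack of inclusions $W\subset V'$ of colength $d$, with $W\in\mathsf F$, maps to $\mathsf P^d$ by remembering $W_1\subset V'$. Let $\mathsf A'^d$ be the $!$-pushforward of $\Psi\otimes\mathsf L$ along this map.

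We use the following theorem of Frenkel, Gaitsgory and Vilonen \cite{FGV}, whose proof was completed in \cite{Ga}. We state it for constructible sheaves, with the homogeneous Fourier transform of \cite{L2} in place of the exponential. The third assertion for all $d\geq0$ is in \cite[\S9]{FGV}.

\begin{thm}\label{t:fgv}
There are shifted irreducible perverse sheaves $\mathsf A^d$ on the stacks $\mathsf{Bun}^d$ with the following properties.
\begin{enumerate}
\item Together they form a Hecke eigensheaf. Its eigenvalue is $\mathsf E$ or $\mathsf E^*$, according to the direction of the modifications.
\item They are cuspidal. In particular, their stalks vanish at all bundles whose largest and smallest Harder--Narasimhan slopes differ by more than a fixed constant.
\item For $d\geq0$, the complex $\varrho^*\mathsf A^d$ is isomorphic to a shift of $\mathsf A'^d$.
\end{enumerate}
\end{thm}

Let $A^d$ be the operator on constructible functions on the real stack $\Bun$ given by
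\[(A^df)(V')=\int_{V\subset V'}b(V'/V)f(V)\,d\chi,\]
where $V$ runs over the real subsheaves of colength $d$. Let $w$ be the trace function of the $!$-pushforward of $\Psi$ to $\mathsf{Bun}^0$.

For a real point $x$, let $\mathsf H_x$ be the complex Hecke functor at $x$ whose kernel is the constant sheaf on $\bP^{n-1}$ in degree zero. Let $e_{x,k}$ and $h_{x,k}$ be the operators on functions defined by the trace functions of the kernels of $\Lambda^k\mathsf H_x$ and $\Sym^k\mathsf H_x$. The kernel of $\Sym^k\mathsf H_x$ is the constant sheaf on the torsion sheaves of length $k$ supported at $x$. So $h_{x,k}$ is integration over all real subsheaves of colength $k$ with quotient supported at $x$. The Koszul identity gives
\begin{equation}\label{koszul}
\Big(\sum_{k=0}^n(-1)^ke_{x,k}t^k\Big)\Big(\sum_{k\geq0}h_{x,k}t^k\Big)=1.
\end{equation}

\begin{lemma}\label{l:trace}
For $d\gg0$ there are nonzero functions $a_d$ and integers $c_d$ such that:
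\begin{enumerate}
\item $A^dw=c_da_d$, where $c_d=\pm1$ if $d-n^2(g-1)$ is odd, and $c_d=0$ otherwise;
\item $e_{x,k}a_d=\binom nka_{d+k}$ for every real point $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d\gg0$. By Theorem \ref{t:fgv}(2), the sheaf $\mathsf A^d$ vanishes outside the open substack over which $\varrho$ is a projective bundle of relative dimension $d-n^2(g-1)-1$. The complex $\mathsf A'^d$ is $\sigma$-equivariant by construction. Pullback along a projective bundle is fully faithful on perverse sheaves. So Theorem \ref{t:fgv}(3) makes $\mathsf A^d$ equivariant, and we put $a_d=\on{tr}(\mathsf A^d)$.

Take traces in the isomorphism between $\varrho_!\mathsf A'^d$ and a shift of $\varrho_!\varrho^*\mathsf A^d$. By \eqref{trL}, we get
\[A^dw=\pm\chi\big(\bP^{\,d-n^2(g-1)-1}(\bR)\big)\,a_d.\]
This is (1).

The first Hecke isomorphism identifies the transform of $\mathsf A^d$ with the external product of $\mathsf A^{d+1}$ and the eigenvalue. That product is a shifted irreducible perverse sheaf, so the isomorphism is $\sigma$-equivariant up to a sign depending only on $d$. Changing the equivariant structures on the $\mathsf A^d$ by signs, we make all these isomorphisms equivariant. This affects only the signs of the $c_d$. The $k$-fold iterate at $(x,\dots,x)$ is equivariant for both $\sigma$ and $S_k$. Its antisymmetric part gives (2), because $\sigma$ acts trivially on $\mathsf E_x$.

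It remains to show that $a_d\neq0$. Choose a real bundle $W\in\mathsf F$ with all $n-1$ extension classes nonzero. Its flag is its Harder--Narasimhan filtration, and so is unique. Hence the stalk of $\mathsf A'^0$ at $(W,W_1)$ is one-dimensional, and so is the stalk of $\mathsf A^0$ at $W$. By the Hecke property for $\Lambda^n$, the same holds for $\mathsf A^{nk}$ at $W(kx)$. Thus $a_{nk}(W(kx))=\pm1$ for all large $k$. By (2), if some $a_d$ vanished then all the later ones would vanish. The lemma follows.
\end{proof}

\subsection{Nonvanishing}

\begin{thm}\label{t:nonzero}
There exist $d>d_0$ and a real bundle $V'$ such that $G^d_{E,V'}\neq0$ for all $E\in\cR(\bC)$.
\end{thm}
\begin{proof}
Let $A_S^d$ be the operator defined like $A^d$, with the kernel \eqref{chiL} in place of $b$. The function $b$ is multiplicative on sheaves with disjoint supports. On the sheaves supported at $x$, it is the kernel of $(\sum_kh_{x,k}t^k)^n$. So \eqref{koszul} gives
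\[\sum_dA_S^dt^d=\prod_{x\in S}\Big(\sum_{k=0}^n(-1)^ke_{x,k}t^k\Big)^n\cdot\sum_dA^dt^d.\]
Apply this to $w$ and use Lemma \ref{l:trace}. With $r=n^2|S|$, we obtain
\[A_S^dw=c_d'a_d\quad\text{for }d\gg0,\qquad\text{where }c_d'=\sum_{i=0}^r(-1)^i\binom ric_{d-i}.\]
If $c_d'$ vanished for all large $d$, then $c_d$ would be a polynomial in $d$ for large $d$. This is impossible, since $c_d$ is zero on one parity class and nonzero on the other. So we can choose $d>d_0$ and $V'$ with $(A_S^dw)(V')\neq0$.

Let $F$ be a constructible complex on $\Bun$ whose stalks have Euler characteristic $w$. For instance, take a direct sum of shifted constant sheaves on strata where $w$ is constant. By \eqref{chiL}, for every $E$ the stalk of $\Av_E^d(F)$ at $V'$ has Euler characteristic $(A_S^dw)(V')\neq0$. By \eqref{duality}, $G^d_{E,V'}\neq0$.
\end{proof}

\section{Eigensheaves}\label{s:eigen}
In this section we prove the results stated in the introduction.

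\subsection{Proof of Theorem \ref{main}}
Choose $d$ and $V'$ as in Theorem \ref{t:nonzero}. Let $\cR^\circ\subset\cR$ be the intersection of the open set of Theorem \ref{t:nilp} with the locus of irreducible local systems. Both are nonempty open subsets of an irreducible variety, so $\cR^\circ$ is dense. The map $\cR\to\Loc$ sending $E$ to $E^\vee$ is smooth. Let $\Loc^\circ$ be the image of $\cR^\circ$. It is open and dense.

Let $E\in\cR^\circ(\bC)$, and write $G=G^d_{E,V'}$. Choose $j:U_m\to\Bun$ such that $G=j_!j^*G$, and put
\[N=j_!j^*\bD G.\]
This complex is constructible. It lies in $\ShvN(\Bun)$, by Theorem \ref{t:nilp} and Lemma \ref{l:trunc}. By \eqref{duality},
\[(\Av_E^d(N)_{V'})^*\is R\Hom(N,\bD G)\is R\Hom(j^*\bD G,j^*\bD G).\]
The right hand side is nonzero, because $j^*G\neq0$. Theorem \ref{t:support} now shows that
\[\Aut_{E^\vee}:=\kappa_{E^\vee}\star N\neq0.\]
This is a Hecke eigensheaf in $\ShvN(\Bun)$ with eigenvalue $E^\vee$.

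The complex $N$ lives on bundles of a single degree. So by \eqref{kappa}, the restriction of $\Aut_{E^\vee}$ to the bundles of any one degree is either zero or of the form $\kappa_{E^\vee}(w)\star N$. By Proposition \ref{p:action}, it is constructible and is an extension by zero from a quasi-compact open substack. This completes the proof. \qed

\subsection{Proof of Corollary \ref{c:real}}
Choose a real local coordinate $t$ at $x$. Consider the stack of real modifications at the pair of points $t=\pm is$, for small $s\geq0$. Over $\Bun\times\{s\geq0\}$, it is locally a product, whose fibre is the real Beilinson--Drinfeld Grassmannian of \cite[\S4]{CN}. The functor $\psi$ is nearby cycles in this Grassmannian as $s\to0$.

So $\psi$ commutes with forming the twisted product with $\Aut_E$. It also commutes with the pushforward defining the Hecke functor, which is proper on supports. Hence $\psi(\mathcal S_\rho)\star_x\Aut_E$ is the nearby cycles of $H_\rho(\Aut_E)$ along the path. That family is $\Aut_E\boxtimes\rho(E)$, and its nearby cycles are $\rho(E)_x\otimes\Aut_E$. \qed

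\subsection{Proof of Corollary \ref{c:faithful}}
A function $f$ on the character variety acts on $\Aut_E$ by the scalar $f(E)$. If it acts by zero on $\ShvN(\Bun)$, then it vanishes on $\Loc^\circ(\bC)$. Since $\Loc$ is smooth and $\Loc^\circ$ is dense, $f=0$. \qed

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BS]{BS} D. Baraglia, L. Schaposnik, \emph{Higgs bundles and $(A,B,A)$-branes}, Comm. Math. Phys. 331 (2014).

\bibitem[BZN]{BZN} D. Ben-Zvi, D. Nadler, \emph{Betti geometric Langlands}, Proc. Sympos. Pure Math. 97.2 (2018).

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[C]{C} T.-H. Chen, \emph{Geometric Langlands on the twistor $\bP^1$ and relative derived Satake}, arXiv:2612.00877.

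\bibitem[CDMN]{CDMN} T.-H. Chen, S. Devalapurkar, M. Macerato, D. Nadler, \emph{Relative Langlands duality for linear periods}, arXiv:2610.31771.

\bibitem[CMNO]{CMNO} T.-H. Chen, M. Macerato, D. Nadler, J. O'Brien, \emph{Quaternionic Satake equivalence}, arXiv:2207.04078.

\bibitem[CN]{CN} T.-H. Chen, D. Nadler, \emph{Real groups, symmetric varieties and Langlands duality}, arXiv:2403.13995.

\bibitem[D]{D} V. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\GL(2)$}, Amer. J. Math. 105 (1983).

\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{Compact generation of the category of $D$-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Ga]{Ga} D. Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).

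\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, et al., \emph{Proof of the geometric Langlands conjecture I--V}, preprints (2024).

\bibitem[KW]{KW} A. Kapustin, E. Witten, \emph{Electric-magnetic duality and the geometric Langlands program}, Commun. Number Theory Phys. 1 (2007).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[L1]{L1} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

\bibitem[L2]{L2} G. Laumon, \emph{Transformation de Fourier homog\`ene}, Bull. Soc. Math. France 131 (2003).

\bibitem[MT]{MT} M. Macerato, J. Taylor, \emph{The real affine Grassmannian and quantum $\on{SL}(2)$}, arXiv:2408.00931.

\bibitem[N]{N} D. Nadler, \emph{Perverse sheaves on real loop Grassmannians}, Invent. Math. 159 (2005).

\bibitem[NY]{NY} D. Nadler, Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

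\bibitem[V]{V} V. Vassiliev, \emph{A geometric realization of the homology of classical Lie groups, and complexes $S$-dual to flag manifolds}, Algebra i Analiz 3 (1991).

\end{thebibliography}

\end{document}
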